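\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Id}{\mathrm{Id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The cubic NLS in the Besicovitch space]{Global well-posedness of the cubic Schr\"odinger equation for almost periodic functions of finite mean mass}
\author{Claude}
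\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the focusing and the defocusing cubic nonlinear Schr\"odinger equation on the line are globally well-posed in the Besicovitch space $\B_2(\R)$: the flow of trigonometric polynomials extends continuously to all almost periodic functions of finite mean mass. The proof combines the Lax pair with a Liouville argument. For quasi-periodic data with $\nu\geq2$ frequencies we also show norm inflation at the Sobolev regularities $0<s\leq\frac{\nu-1}{2}$.
\end{abstract}

\maketitle

\section{Introduction}

We study the cubic nonlinear Schr\"odinger equation
\begin{equation}
\label{eq:NLS}
\left\{ \begin{array}{cl}
i \partial_t u + \partial_x^2 u &= 2\sigma |u|^2 u, \quad (t,x) \in \R \times \R, \\
u(0) &= f
\end{array} \right.
\end{equation}
with almost periodic initial data. The equation is defocusing for $\sigma=1$ and focusing for $\sigma=-1$. Its simplest conserved quantity is the mean mass
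\begin{equation*}
\| f \|_{\mathcal{L}^2_x}^2 = \lim_{L \to \infty} \frac{1}{2L} \int_{-L}^L |f(x)|^2 dx.
\end{equation*}
Completing the trigonometric polynomials in this norm gives the Besicovitch space $\B_2(\R)$. It consists of the series $\sum_{\lambda\in\R} \hat f(\lambda) e^{i\lambda x}$ with square summable coefficients. If $\omega\in\R^\nu_{>0}$ has rationally independent entries, we let $\Lambda=\omega\cdot\Z^\nu$ and $b=\nu-1$, and we measure functions with frequencies in $\Lambda$ by
\begin{equation*}
\| f \|^2_{\mathcal{H}^s_\Lambda} = \sum_{n \in \Z^\nu} (1+|n|)^{2s} |\hat f(n\cdot\omega)|^2 .
\end{equation*}

Oh \cite{Oh} solved \eqref{eq:NLS} locally in time when $\hat f\in\ell^1$. Schippa \cite[Theorem~1.3]{Schippa} obtained local well-posedness in $\mathcal{H}^s_\Lambda$ for $s>\frac b2$ from Strichartz estimates, which were later refined by Inami \cite{Inami}. Schippa also proved that the data-to-solution mapping is not $C^3$ for $s<\frac b2$. He singled out $\mathcal{L}^2_x$ as the natural space for a global theory, expected that complete integrability would be needed, and noted that the answer might depend on $\Lambda$ and $\sigma$.

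Global results have since been obtained for bounded, continuous data. Fillman--Li--Luki\'c--Zhou \cite{FLLZ} treated the defocusing equation under spectral hypotheses, which hold for small analytic data with diophantine frequencies. Kotani--Wang--Xu--Zhang \cite{KWXZ} constructed global solutions for data in $W^{5,\infty}(\R)$ and proved global well-posedness in the modulation space $M^5_{\infty,1}(\R)$, for both signs. Klaus \cite{Klaus} reached $M_{\infty,1}(\R)$ in the defocusing case. None of the above results applies, even locally in time, to a general Bohr-almost periodic function, or to the sum of square waves $\operatorname{sgn}(\sin x)+\operatorname{sgn}(\sin \sqrt2 x)$ familiar from the work of Chapouto--Killip--Vi\c{s}an \cite{CKV} on KdV.

\smallskip

We solve the problem in $\mathcal{L}^2_x$, for both signs and every set of frequencies:

\begin{theorem}[Global well-posedness in $\B_2$]
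\label{thm:GWP}
Let $\sigma\in\{1,-1\}$. There is a unique family of mappings $S(t):\B_2(\R)\to\B_2(\R)$, $t\in\R$, with the following properties:
\begin{itemize}
\item[(i)] For every compact interval $I$, the mapping $f\mapsto S(\cdot)f$ is continuous from $\B_2(\R)$ to $C(I,\B_2(\R))$.
\item[(ii)] If $\Lambda=\omega\cdot\Z^\nu$, $s>\frac b2$, and $f\in\mathcal{H}^s_\Lambda$, then $S(t)f$ equals the solution to \eqref{eq:NLS} from \cite{Schippa} as long as the latter exists.
\end{itemize}
Moreover, $S(t+t')=S(t)S(t')$, $\|S(t)f\|_{\mathcal{L}^2_x}=\|f\|_{\mathcal{L}^2_x}$, and the frequencies of $S(t)f$ lie in the additive group generated by those of $f$.
\end{theorem}

In particular, \eqref{eq:NLS} is globally well-posed in $\mathcal{H}^0_\Lambda$, and every solution from \cite{Schippa} continues in this space for all times. Since $|u|^2u$ is not defined on $\B_2(\R)$, well-posedness is understood as unique continuous extension of the classical flow, as in \cite{KV,HGKV}. We do not claim that the $\mathcal{H}^s_\Lambda$-norm remains finite for every $s>\frac b2$. Nor does Theorem \ref{thm:GWP} contain the results of \cite{KWXZ,Klaus}, which give control in stronger norms and do not require almost periodicity.

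\smallskip

The regularities between Theorem \ref{thm:GWP} and \cite{Schippa} are all ill-posed, including the endpoint:

\begin{theorem}[Norm inflation]
\label{thm:Inflation}
Let $\sigma\in\{1,-1\}$, $\nu\geq2$, and $0<s\leq\frac b2$. For every $\varepsilon>0$ there are $t\in(0,\varepsilon)$ and a solution $u\in\bigcap_{k}C([0,t],\mathcal{H}^k_\Lambda)$ to \eqref{eq:NLS} with
\begin{equation*}
\|u(0)\|_{\mathcal{H}^s_\Lambda}<\varepsilon,\qquad \|u(t)\|_{\mathcal{H}^s_\Lambda}>\varepsilon^{-1}.
\end{equation*}
\end{theorem}

Hence, for $s\geq0$, local well-posedness in $\mathcal{H}^s_\Lambda$ holds if and only if $s=0$ or $s>\frac{\nu-1}2$.

\medskip

Almost periodicity enters the proof of Theorem \ref{thm:GWP} only through translation invariance of the mean. So we work with random fields on a probability space $(\Omega,\PP)$.

\begin{definition}
Let $\X$ be the Fr\'echet space of measurable $w:\Omega\times\R\to\C$ with $\E\int_{-k}^k|w|^2dx<\infty$ for all $k\in\N$. We call $w\in\X$ \emph{stationary} if its law on $L^2_{\mathrm{loc}}(\R)$ is translation invariant, and then we let $M(w)=\E\int_0^1|w|^2dx$.

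Let $I\ni0$ be a compact interval. A \emph{regular solution} is a random smooth solution $u$ to the equation in \eqref{eq:NLS} on $I\times\R$, such that $u$ and each of its derivatives are bounded on $\Omega\times I\times\R$, and the law of $u(\cdot,\cdot+y)$ does not depend on $y\in\R$.
\end{definition}

\begin{theorem}[Stability of stationary solutions]
\label{thm:Stability}
Let $\sigma\in\{1,-1\}$, and let $u_n$ be regular solutions on a common probability space with $u_n(0)\to u_0$ in $\X$. Then $u_n$ converges in $C(I,\X)$, and the limit depends only on $u_0$.
\end{theorem}

The bounds on $u_n$ need not be uniform in $n$, and the $u_n$ need not be jointly stationary. This will allow us to use periodic solutions with growing periods. The proof has three steps:
\begin{itemize}
\item[(i)] The mean mass can be read off from the growth of the spatial transfer matrices at large spectral parameter $z$. This growth is almost conserved, which rules out a loss of mass in weak limits.
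\item[(ii)] The transfer matrices in time of two solutions with almost the same data have a quotient $G(z)$. By the compactness from (i), it is close to the identity for most large $z$.
\item[(iii)] The mass alone shows that $G$ is entire of order at most two. This forces $G(0)$ to be close to the identity, and the solutions to be close.
\end{itemize}
The last step tolerates an exceptional set of spectral parameters of density zero. For this reason we need not locate the non-real spectrum in the focusing case.

\smallskip

Several ingredients have earlier models. The Lax pair is due to Zakharov--Shabat \cite{ZS}. Conservation of the Lyapunov exponent goes back to Johnson--Moser \cite{JM} for KdV, and is shown in \cite{KWXZ} for smooth solutions to \eqref{eq:NLS}. Averaging Riccati identities is typical of Kotani theory \cite{Kotani}, and related positive densities are used in \cite{Klaus}. Deriving compactness from a conserved spectral quantity is a key step in \cite{KV,HGKV}. The use of an entire quotient follows uniqueness proofs in inverse spectral theory, see Bennewitz \cite{Bennewitz}. Long-period limits were taken by Bourgain \cite{Bourgain2000} for the defocusing Gibbs measure. Theorem \ref{thm:Inflation} rests on the small dispersion analysis of Christ--Colliander--Tao \cite{CCT}. For the hyperbolic equation on $\T^2$, norm inflation up to and including $s=\frac12$ was proved by Shen--Wang \cite{SW}.

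\medskip

\emph{Outline of the paper.} Section \ref{section:Preliminaries} collects facts on stationary fields and the Lax pair. Step (i) is carried out in Section \ref{section:Growth}, and steps (ii) and (iii) in Section \ref{section:Stability}. We deduce Theorem \ref{thm:GWP} in Section \ref{section:GWP}. The examples for Theorem \ref{thm:Inflation} are constructed in Section \ref{section:Examples}.

\medskip

\textbf{Basic notations:}
\begin{itemize}
\item $|\cdot|$ is the Euclidean norm of a vector and $\|\cdot\|$ the operator norm of a matrix.
\item $\C_+$ is the open upper half-plane, and $\eta=\Im z$.
\item Implicit constants may depend on $I$ and on a bound for the mean masses. From Section \ref{section:Growth} on they may also depend on a fixed $\zeta\in\C_+$.
\end{itemize}

\section{Preliminaries}
\label{section:Preliminaries}

\subsection{Stationary fields}

If $w$ is stationary, then $\E\int_x^y|w|^2=(y-x)M(w)$. For a regular solution $M(u(t))$ is constant. This follows by integrating $\partial_t|u|^2=-2\partial_x\Im(\bar u\partial_xu)$ over $\Omega\times[0,1]$.

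For stationary fields we write $w_j\Rightarrow w$ if there are copies (fields with the same laws) $\tilde w_j$, $\tilde w$ on one probability space with $\tilde w_j\to\tilde w$ in $\X$.

Fix $0\leq\rho\in C_c^\infty(0,1)$ with $\int\rho=1$. Let $\pi_N$ be the nearest point projection of $\C$ onto the closed disc of radius $N$, and let $\Theta_Nw=N\rho(N\cdot)*\pi_N(w)$. The mapping $\Theta_N$ is continuous on $\X$ and commutes with translations. We have $|\partial_x^k\Theta_Nw|\lesssim_kN^{k+1}$, and $\Theta_Nw\to w$ in $\X$ as $N\to\infty$. Consequently, $w_j\Rightarrow w$ implies
\begin{equation}
\label{eq:Regularization}
M(w_j)\to M(w),\qquad \lim_{N\to\infty}\limsup_{j\to\infty}M(w_j-\Theta_Nw_j)=0.
\end{equation}

\subsection{Transfer matrices}

For $w\in L^2_{\mathrm{loc}}(\R)$ and $z\in\C$ consider
\begin{equation}
\label{eq:LaxX}
\partial_x\psi=\mathsf{U}\psi,\qquad \mathsf{U}=\begin{pmatrix}0&w\\ \sigma\bar w&2iz\end{pmatrix}.
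\end{equation}
Let $T_w(x,y;z)$ be the matrix which maps $\psi(y)$ to $\psi(x)$. For unit vectors $e$ and $y\leq x$,
\begin{equation}
\label{eq:TrivialBound}
\big|\log|T_w(x,y;z)e|\big|\leq\int_y^x(2|z|+|w|).
\end{equation}
If $w_n\to w$ weakly in $L^2_{\mathrm{loc}}$, then $T_{w_n}(x,y;z)\to T_w(x,y;z)$. Indeed, $T_{w_n}(\cdot,y;z)$ is bounded in $H^1_{\mathrm{loc}}$, hence precompact for locally uniform convergence, and every limit solves the integral form of \eqref{eq:LaxX}. Note also that $T_w(\cdot,0;0)$ determines $w$.

With a non-zero solution to \eqref{eq:LaxX} we associate
\begin{equation*}
q=\frac{|\psi_2|^2}{|\psi|^2},\qquad p=\frac{\psi_2\bar\psi_1}{|\psi|^2},\qquad d=\frac{|\partial_x\psi|}{|\psi|}.
\end{equation*}
Then $|p|^2\leq q\leq1$ and $d\leq2|z|+|w|$. Directly from \eqref{eq:LaxX},
\begin{align}
\label{eq:LogDerivative}
\partial_x\log|\psi|&=-2\eta q+(1+\sigma)\Re(wp),\\
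\label{eq:dSquare}
d^2&=|w|^2+4|z|^2q+2\sigma\Re(2izwp),\\
\label{eq:Riccati}
\partial_xp&=2izp+\sigma\bar w+r,
\end{align}
where $r=(1-\sigma)\bar wq-2p\,\partial_x\log|\psi|$ satisfies $|r|\leq4(|w|+|z|)q$.

\subsection{The Lax pair}

Let $u$ be a smooth solution to \eqref{eq:NLS}. We take $w=u(t)$ in \eqref{eq:LaxX} and add the equation
\begin{equation}
\label{eq:LaxT}
\partial_t\psi=\mathsf{V}\psi,\qquad
\mathsf{V}=\begin{pmatrix}-i\sigma|u|^2&2zu+i\partial_xu\\ \sigma(2z\bar u-i\partial_x\bar u)&4iz^2+i\sigma|u|^2\end{pmatrix}.
\end{equation}
This is the Zakharov--Shabat system with solutions multiplied by $e^{izx+2iz^2t}$. The compatibility condition $\partial_t\mathsf{U}-\partial_x\mathsf{V}+[\mathsf{U},\mathsf{V}]=0$ is equivalent to \eqref{eq:NLS}. Let $\Phi_u(t,x;z)$ be the matrix solution to \eqref{eq:LaxT} with $\Phi_u(0,x;z)=\Id$. It is invertible and entire in $z$. If $\psi(0,\cdot)$ solves \eqref{eq:LaxX} at time zero, then $\psi(t,x)=\Phi_u(t,x;z)\psi(0,x)$ solves both equations. In other words,
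\begin{equation}
\label{eq:Conjugation}
T_{u(t)}(x,y;z)=\Phi_u(t,x;z)\,T_{u(0)}(x,y;z)\,\Phi_u(t,y;z)^{-1}.
\end{equation}

The following estimate controls the time evolution without derivatives of $u$.

\begin{lemma}
\label{lem:TimeEvolution}
Let $F(\psi)=(\log|\psi|,\psi/|\psi|)$. For a non-zero solution to \eqref{eq:LaxX} and \eqref{eq:LaxT}, $t\in I$, and $y\in\R$, we have with an absolute constant
\begin{equation*}
\begin{split}
|F(\psi(t,y))-F(\psi(0,y))|&\lesssim\int_y^{y+1}\big(d(0,x)+d(t,x)\big)dx\\
&\quad+\int_I\int_y^{y+1}(d+d^2+|u|d)\,dx\,dt'.
\end{split}
\end{equation*}
\end{lemma}

\begin{proof}
Differentiating \eqref{eq:LaxX} and comparing with \eqref{eq:LaxT}, we obtain equations in which $z$ no longer occurs:
\begin{equation*}
\partial_t\psi_1=i\partial_x^2\psi_1-2iu\,\partial_x\psi_2,\qquad
\partial_t\psi_2=-i\partial_x^2\psi_2+2i\sigma\bar u\,\partial_x\psi_1.
\end{equation*}
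The real derivatives of $F$ satisfy $|D^kF(\psi)|\lesssim|\psi|^{-k}$ for $k=1,2$. With $J=\operatorname{diag}(1,-1)$, the chain rule gives
\begin{equation*}
\partial_tF(\psi)=\partial_x\big(DF(\psi)[iJ\partial_x\psi]\big)+\mathcal{O}(d^2+|u|d),
\end{equation*}
and the expression under $\partial_x$ is $\mathcal{O}(d)$. We multiply by $\rho(x-y)$, integrate in space and time, and integrate by parts in $x$. It remains to note that $|\partial_xF(\psi)|\lesssim d$, so that at any fixed time $\int\rho(x-y)F(\psi(x))dx$ differs from $F(\psi(y))$ by $\mathcal{O}(\int_y^{y+1}d)$.
\end{proof}

Inserting $d\leq2|z|+|u|$, we find for every unit vector $e$ and all $z\in\C$
\begin{equation}
\label{eq:OrderTwo}
\big|\log|\Phi_u(t,y;z)e|\big|\lesssim(1+|z|^2)K_u(t,y),
\end{equation}
where
\begin{equation*}
K_u(t,y)=1+\int_y^{y+1}\Big(|u(0,x)|^2+|u(t,x)|^2+\int_I|u(t',x)|^2dt'\Big)dx.
\end{equation*}
Thus \eqref{eq:OrderTwo} bounds both $\log\|\Phi_u\|$ and $\log\|\Phi_u^{-1}\|$. For regular solutions we have $\E K_u(t,y)\lesssim1+M(u(0))$.

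\section{Growth of transfer matrices and compactness}
\label{section:Growth}

For $\zeta\in\C_+$ and $\kappa\geq2$ we use the notations
\begin{equation*}
z=\kappa\zeta,\qquad\ell=\kappa^4,\qquad\langle h\rangle=\frac1\ell\,\E\int_0^\ell h(x)dx.
\end{equation*}
For a stationary field $w$ and a random non-zero solution $\psi$ to \eqref{eq:LaxX} define
\begin{equation*}
g(\psi)=\frac{2|z|^2}{\eta\ell}\,\E\log\frac{|\psi(\ell)|}{|\psi(0)|},\qquad
\Gamma_\kappa(\zeta;w)=\frac{2|z|^2}{\eta\ell}\,\E\log\|T_w(\ell,0;z)\|.
\end{equation*}
Both are finite by \eqref{eq:TrivialBound}, and $g(\psi)\leq\Gamma_\kappa(\zeta;w)$.

Let $\xi=(1,e^{i\alpha})^\top$, where $\alpha$ is uniformly distributed on $[0,2\pi]$ and independent of all fields. (We enlarge the probability space when necessary.) For a fixed invertible matrix $T$, subharmonicity shows that $\E\log|T\xi|$ is at least the logarithm of the length of either column of $T$. So $\E\log|T\xi|=\log\|T\|+\mathcal{O}(1)$, and
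\begin{equation}
\label{eq:RandomVector}
\psi(0)=\xi\quad\text{implies}\quad g(\psi)=\Gamma_\kappa(\zeta;w)+\mathcal{O}(\kappa^{-3}).
\end{equation}

\subsection{Large spectral parameters}

We show that a solution with nearly maximal growth varies slowly on unit intervals.

\begin{lemma}
\label{lem:Defect}
Let $\zeta\in\C_+$, $\kappa_j\to\infty$, $w_j\Rightarrow w$, and $M=M(w)$. Let $\psi^{(j)}$ be a random non-zero solution to \eqref{eq:LaxX} with potential $w_j$ and $z=\kappa_j\zeta$. If $\inf_jg(\psi^{(j)})>-\infty$, then $|z|^2\langle q\rangle$ is bounded, and as $j\to\infty$
\begin{equation}
\label{eq:Defect}
4|z|^2\langle q\rangle=M+\langle d^2\rangle+o(1),\qquad g(\psi^{(j)})=\sigma M-\langle d^2\rangle+o(1).
\end{equation}
\end{lemma}

\begin{proof}
Averaging \eqref{eq:LogDerivative} gives
\begin{equation}
\label{eq:AveragedGrowth}
g(\psi^{(j)})=-4|z|^2\langle q\rangle+(1+\sigma)\frac{2|z|^2}{\eta}\Re\langle w_jp\rangle.
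\end{equation}
The last term is $\mathcal{O}(|z|\langle q\rangle^{1/2})$ by the Cauchy--Schwarz inequality. Hence $|z|^2\langle q\rangle$ is bounded. It follows that $H=2izp+\sigma\bar w_j$ satisfies $\langle|H|^2\rangle\lesssim1$, and that $\langle|p|\rangle+\langle|r|\rangle\lesssim\kappa_j^{-1}$.

By \eqref{eq:Riccati} we have $H=\partial_xp-r$. An integration by parts yields
\begin{equation*}
|\langle(\Theta_Nw_j)H\rangle|\lesssim_N\ell^{-1}+\langle|p|\rangle+\langle|r|\rangle\to0.
\end{equation*}
On the other hand, $|\langle(w_j-\Theta_Nw_j)H\rangle|\lesssim M(w_j-\Theta_Nw_j)^{1/2}$. By \eqref{eq:Regularization} we conclude $\langle w_jH\rangle\to0$, that is,
\begin{equation*}
2iz\langle w_jp\rangle\to-\sigma M.
\end{equation*}
Now the average of \eqref{eq:dSquare} is the first identity in \eqref{eq:Defect}. Since $\Re\frac{-1}{2iz}=\frac{\eta}{2|z|^2}$, the last term in \eqref{eq:AveragedGrowth} tends to $(1+\sigma)\sigma M=(1+\sigma)M$. This gives the second identity.
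\end{proof}

\begin{proposition}[Recovering the mass]
\label{prop:Mass}
Let $w$ be stationary. Every sequence $\kappa_j\to\infty$ has a subsequence along which $\Gamma_{\kappa_j}(\zeta;w)\to\sigma M(w)$ for almost every $\zeta\in\C_+$.
\end{proposition}

\begin{proof}
Let $M=M(w)$. Lemma \ref{lem:Defect} with $w_j=w$ and \eqref{eq:RandomVector}, applied along any sequence on which $\Gamma_\kappa$ is bounded from below, show that
\begin{equation}
\label{eq:UpperBound}
\limsup_{\kappa\to\infty}\Gamma_\kappa(\zeta;w)\leq\sigma M\qquad\text{for all }\zeta\in\C_+.
\end{equation}
For the lower bound we consider the solution with $\psi(0)=(1,0)^\top$.

\smallskip

\emph{The case $\sigma=1$.} The function $Q=|\psi_1|^2-|\psi_2|^2$ satisfies $Q(0)=1$ and $\partial_xQ=4\eta|\psi_2|^2\geq4\eta qQ$. Therefore $|\psi(\ell)|^2\geq Q(\ell)\geq\exp(4\eta\int_0^\ell q)$, which gives $g(\psi)\geq4|z|^2\langle q\rangle\geq0$. By the first identity in \eqref{eq:Defect}, $\Gamma_\kappa(\zeta;w)\geq M-o(1)$. So we have convergence for every $\zeta$.

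\smallskip

\emph{The case $\sigma=-1$.} By \eqref{eq:LogDerivative}, $\|T_w(x,0;z)\|\leq1$ for $x\geq0$ and $z\in\C_+$. In particular, $\Gamma_\kappa\leq0$. For fixed $\ell$ let $A(z)=\psi_1(\ell;z)$ and $m=\int_0^\ell|w|^2$. We use the following form of the classical trace formula (cf. \cite{FT}):
\begin{equation}
\label{eq:Trace}
\int_\R-\log|A(\lambda+i\eta)|\,d\lambda\leq\frac\pi2m,\qquad\eta>0.
\end{equation}
To verify it, take $z=iy$ with $y>\eta$. Then $\psi_2(x)=-\int_0^xe^{-2y(x-x')}(\bar w\psi_1)(x')dx'$, so $\|\psi_2\|_{L^2(0,\ell)}\leq m^{1/2}/(2y)$ and $|A(iy)-1|=|\int_0^\ell w\psi_2|\leq m/(2y)$. Since $A$ is holomorphic and $|A|\leq1$ on $\C_+$,
\begin{equation*}
\frac1\pi\int_\R\frac{y-\eta}{\lambda^2+(y-\eta)^2}\big(-\log|A(\lambda+i\eta)|\big)d\lambda\leq-\log|A(iy)|.
\end{equation*}
We multiply by $y$ and let $y\to\infty$. Fatou's lemma gives \eqref{eq:Trace}.

On any horizontal line in $\C_+$, $d\mu=\frac{\Im\zeta}{\pi|\zeta|^2}d\Re\zeta$ is a probability measure. Because $\|T_w(\ell,0;z)\|\geq|A(z)|$, the expectation of \eqref{eq:Trace} yields $\int(\Gamma_\kappa+M)d\mu\geq0$. Consequently,
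\begin{equation*}
\int|\Gamma_\kappa+M|\,d\mu\leq2\int(\Gamma_\kappa+M)_+\,d\mu\to0
\end{equation*}
by \eqref{eq:UpperBound}, $\Gamma_\kappa\leq0$, and dominated convergence. By Fubini's theorem, $\Gamma_\kappa\to-M$ locally in measure on $\C_+$, which implies the claim.
\end{proof}

\subsection{No loss of mass}

Suppose that $w_n$, $w$ are stationary, $M(w_n)$ is bounded, and almost surely $w_n\to w$ weakly in $L^2_{\mathrm{loc}}$. Then the transfer matrices converge almost surely, and $\log\|T_{w_n}(\ell,0;z)\|$ is bounded in $L^2(\Omega)$ by \eqref{eq:TrivialBound}. Hence,
\begin{equation}
\label{eq:GammaContinuity}
\Gamma_\kappa(\zeta;w_n)\to\Gamma_\kappa(\zeta;w)\qquad\text{for fixed }\kappa,\zeta.
\end{equation}
Passing to subsequences, we see that the same holds if $w_n\to w$ in $\X$.

\begin{proposition}[Compactness]
\label{prop:Compactness}
Let $u_n$ be as in Theorem \ref{thm:Stability} and $t_n\in I$. Then there is a stationary field $w$ such that $u_n(t_n)\Rightarrow w$ along a subsequence.
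\end{proposition}

\begin{proof}
The field $u_0$ is stationary, and $w_n=u_n(t_n)$ satisfies $M(w_n)\to M(u_0)$. By the Cauchy--Schwarz inequality and the Arzel\`a--Ascoli theorem, the random variables
\begin{equation*}
\Big(x\mapsto\int_0^xw_n,\ \big(\|w_n\|_{L^2(-k,k)}\big)_{k\in\N}\Big)\in C(\R)\times\R^{\N}
\end{equation*}
are tight. By the theorems of Prokhorov and Skorokhod, we can pass to a subsequence and to copies for which they converge almost surely. Then almost surely $w_n$ converges weakly in $L^2_{\mathrm{loc}}$ to some $w$, which is stationary. By Vitali's theorem and the bound on the masses, $w_n\to w$ also weakly in $L^2(\Omega\times(-k,k))$ for every $k$. The convergence is strong once we show $M(w)=M(u_0)$.

By \eqref{eq:Conjugation} and \eqref{eq:OrderTwo}, uniformly in $n$,
\begin{equation*}
|\Gamma_\kappa(\zeta;w_n)-\Gamma_\kappa(\zeta;u_n(0))|\lesssim\frac{\kappa}{\ell}\,\kappa^2=\kappa^{-1}.
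\end{equation*}
By \eqref{eq:GammaContinuity} it follows that $|\Gamma_\kappa(\zeta;w)-\Gamma_\kappa(\zeta;u_0)|\lesssim\kappa^{-1}$ for every $\zeta$. Applying Proposition \ref{prop:Mass} to $w$ and to $u_0$ gives $M(w)=M(u_0)$.
\end{proof}

\section{Stability of stationary solutions}
\label{section:Stability}

Throughout this section $u_n$ and $v_n$ are regular solutions with $u_n(0)\to u_0$ and $v_n(0)\to u_0$ in $\X$, and $t_n\in I$. We study the random entire functions
\begin{equation*}
G_n(z)=\Phi_{u_n}(t_n,0;z)\,\Phi_{v_n}(t_n,0;z)^{-1}.
\end{equation*}
By \eqref{eq:OrderTwo} there are random variables $K_n\geq1$ with
\begin{equation}
\label{eq:GOrderTwo}
\log\|G_n(z)\|\leq K_n(1+|z|^2)\quad\text{for all }z\in\C,\qquad\sup_n\E K_n<\infty.
\end{equation}
We call random variables $Y_{j,n}$ \emph{negligible} if $\lim_{j\to\infty}\limsup_{n\to\infty}\PP(|Y_{j,n}|>\varepsilon)=0$ for every $\varepsilon>0$.

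\subsection{Asymptotics of the quotient}

\begin{lemma}
\label{lem:FixedVector}
Let $\zeta\in\C_+$ and $\kappa_j\to\infty$ satisfy $\Gamma_{\kappa_j}(\zeta;u_0)\to\sigma M(u_0)$. Then there are random unit vectors $e=e^{j,n}$ such that the second component $e_2$ and $G_n(\kappa_j\zeta)e-e$ are negligible.
\end{lemma}

\begin{proof}
We take $\kappa=\kappa_j$ and suppress $z=\kappa_j\zeta$ in the notation. Consider the solution
\begin{equation*}
\psi(t,x)=\Phi_{u_n}(t,x)T_{u_n(0)}(x,0)\xi
\end{equation*}
to \eqref{eq:LaxX} and \eqref{eq:LaxT}. By \eqref{eq:OrderTwo} at $y=0$ and $y=\ell$, and by \eqref{eq:RandomVector},
\begin{equation}
\label{eq:GrowthConserved}
g(\psi(t,\cdot))=\Gamma_{\kappa_j}(\zeta;u_n(0))+\mathcal{O}(\kappa_j^{-1})
\end{equation}
uniformly in $n$ and $t\in I$. We claim that
\begin{equation}
\label{eq:SmallDefect}
\lim_{j\to\infty}\limsup_{n\to\infty}D_{j,n}=0,\qquad D_{j,n}=\sup_{t\in I}\langle d(t,\cdot)^2+q(t,\cdot)\rangle.
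\end{equation}
Suppose not. Then, along a subsequence of $j$, there are $n_j\uparrow\infty$ and $t_j'\in I$ for which $\langle d^2+q\rangle\geq c>0$. By \eqref{eq:GammaContinuity} we can take $n_j$ so large that the right-hand side of \eqref{eq:GrowthConserved} tends to $\sigma M(u_0)$. By Proposition \ref{prop:Compactness} we can also suppose that $u_{n_j}(t_j')\Rightarrow w$, and then $M(w)=M(u_0)$. Lemma \ref{lem:Defect} gives $\langle d^2+q\rangle\to0$, a contradiction.

Let $y=\beta(\ell-1)$, where $\beta$ is uniformly distributed on $[0,1]$ and independent of $\alpha$ and of all fields. Taking expectations in Lemma \ref{lem:TimeEvolution} and using the Cauchy--Schwarz inequality, we find
\begin{equation}
\label{eq:SlowEvolution}
\E|F(\psi(t_n,y))-F(\psi(0,y))|+\E q(0,y)\lesssim D_{j,n}+D_{j,n}^{1/2}.
\end{equation}
By stationarity of $u_n$, the pairs
\begin{equation*}
\big(\psi(0,y),\Phi_{u_n}(t_n,y)\big)\quad\text{and}\quad\big(T_{u_n(0)}(0,-y)\xi,\Phi_{u_n}(t_n,0)\big)
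\end{equation*}
have the same law. Write $\Phi=\Phi_{u_n}(t_n,0)$, and let $a$ be the unit vector in the direction of $T_{u_n(0)}(0,-y)\xi$. Differences of $F$ do not change if both arguments are multiplied by the same positive number. So the left-hand side of \eqref{eq:SlowEvolution} equals $\E|F(\Phi a)-F(a)|+\E|a_2|^2$. By \eqref{eq:SmallDefect}, $\Phi a-a$ and $a_2$ are negligible.

Define $\Phi'$ and $a'$ in the same way from $v_n$, with the same $\alpha$ and $\beta$. Then $\Phi'a'-a'$ and $a_2'$ are negligible. For fixed $j$, we have $a-a'\to0$ in probability as $n\to\infty$, since both data converge to $u_0$, and $\|\Phi\|$ is bounded in probability by \eqref{eq:OrderTwo}. Hence $a-a'$ and $\Phi(a-a')$ are negligible, and so is
\begin{equation*}
(G_n-\Id)\Phi'a'=\Phi(a'-a)+(\Phi a-a)+(a-a')+(a'-\Phi'a').
\end{equation*}
The vector $e=\Phi'a'/|\Phi'a'|$ has the required properties.
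\end{proof}

\begin{proposition}
\label{prop:Asymptotics}
For every $\varepsilon>0$ we have, with $d\zeta$ denoting area measure,
\begin{equation*}
\lim_{\kappa\to\infty}\limsup_{n\to\infty}\int_{|\zeta|<1}\PP\big(\|G_n(\kappa\zeta)-\Id\|>\varepsilon\big)d\zeta=0.
\end{equation*}
\end{proposition}

\begin{proof}
We obtain a second almost fixed vector by symmetry. Let $\check G_n$ be the quotient formed from the regular solutions $u_n(t,-x)$ and $v_n(t,-x)$. Their data converge to $\check u_0=u_0(-\cdot)$. Let $\Sigma=\left(\begin{smallmatrix}0&1\\ \sigma&0\end{smallmatrix}\right)$ and $J=\operatorname{diag}(1,-1)$. The matrix $\mathsf{V}_0=\mathsf{V}-2iz^2\Id$ satisfies $\overline{\mathsf{V}_0(\bar z)}=\Sigma\mathsf{V}_0(z)\Sigma^{-1}$, and it turns into $J\mathsf{V}_0J$ when $z$ and $\partial_xu$ change sign. The scalar term $2iz^2$ does not affect the quotients. Therefore,
\begin{equation}
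\label{eq:Symmetry}
\overline{G_n(\bar z)}=\Sigma G_n(z)\Sigma^{-1},\qquad G_n(z)=J\check G_n(-z)J=R\,\overline{\check G_n(-\bar z)}\,R^{-1},
\end{equation}
where $R=J\Sigma^{-1}$ is unitary and antidiagonal.

Let $\kappa_j\to\infty$. By Proposition \ref{prop:Mass} we can pass to a subsequence such that, for almost every $\zeta\in\C_+$, Lemma \ref{lem:FixedVector} applies to $G_n$ at $\zeta$ and to $\check G_n$ at $-\bar\zeta$. Call the resulting vectors $e$ and $\check e$, and let $e'=R\overline{\check e}$. By \eqref{eq:Symmetry}, $G_n(\kappa_j\zeta)e'-e'$ and the \emph{first} component of $e'$ are negligible. So the matrix with columns $e,e'$ differs from a diagonal unitary matrix by a negligible one. We conclude that $\|G_n(\kappa_j\zeta)-\Id\|$ is negligible.

By the first identity in \eqref{eq:Symmetry}, this holds for almost every $\zeta\in\C$. Fatou's lemma in $n$ and dominated convergence in $j$ give the claim along the subsequence. This suffices because the original sequence was arbitrary.
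\end{proof}

\subsection{A Liouville argument}

We use a random version of a standard growth estimate for subharmonic functions.

\begin{proposition}
\label{prop:Liouville}
We have $G_n(0)\to\Id$ in probability.
\end{proposition}

\begin{proof}
Fix $\varepsilon>0$. The function $h(z)=\log^+(\|G_n(z)-\Id\|/\varepsilon)$ is continuous, non-negative, and subharmonic. Let $m_k$ be its maximum on $B_k=\{|z|\leq2^k\}$, and let $\delta_k$ be the proportion of the area of $B_k$ on which $h>0$. The mean value inequality on discs of radius $2^{k-1}$ centered in $B_{k-1}$ shows
\begin{equation*}
m_{k-1}\leq\min(1,4\delta_k)\,m_k.
\end{equation*}
Suppose that $\delta_k\leq2^{-7}$ for at least $N$ of the indices $k=1,\ldots,2N$. Then, by \eqref{eq:GOrderTwo},
\begin{equation*}
h(0)\leq m_0\leq2^{-5N}m_{2N}\lesssim_\varepsilon2^{-N}K_n.
\end{equation*}
Otherwise, $\sum_{k=1}^{2N}\delta_k\geq2^{-7}N$. By Markov's inequality,
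\begin{equation*}
\limsup_{n\to\infty}\PP\big(h(0)>\log2\big)\lesssim_\varepsilon2^{-N}+\frac1N\sum_{k=1}^{2N}\limsup_{n\to\infty}\E\delta_k.
\end{equation*}
By Proposition \ref{prop:Asymptotics} the summands tend to zero as $k\to\infty$. Letting $N\to\infty$ we obtain $\PP(\|G_n(0)-\Id\|>2\varepsilon)\to0$.
\end{proof}

\subsection{Proof of stability}

\begin{proof}[Proof~of~Theorem~\ref{thm:Stability}]
We compare pairs of sequences, in the manner of Gy\"ongy--Krylov \cite{GK}. It suffices to show that for any $u_n$, $v_n$, $t_n$ as above and $k\in\N$,
\begin{equation}
\label{eq:Goal}
\E\int_{-k}^k|u_n(t_n)-v_n(t_n)|^2dx\to0\quad\text{along a subsequence.}
\end{equation}
Indeed, applied to two subsequences of one sequence, this gives the Cauchy property in $C(I,\X)$. Applied to two different sequences, it shows that their limits agree.

Let $x\in\R$. Proposition \ref{prop:Liouville} also applies to the solutions translated by $x$. Thus,
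\begin{equation*}
\Phi_{u_n}(t_n,x;0)\,\Phi_{v_n}(t_n,x;0)^{-1}\to\Id\quad\text{in probability.}
\end{equation*}
Both factors and their inverses are bounded in probability by \eqref{eq:OrderTwo}. The spatial transfer matrices of $u_n(0)$ and $v_n(0)$ converge in probability to that of $u_0$. So \eqref{eq:Conjugation} implies
\begin{equation}
\label{eq:TransferClose}
T_{u_n(t_n)}(x,0;0)-T_{v_n(t_n)}(x,0;0)\to0\quad\text{in probability.}
\end{equation}

By Proposition \ref{prop:Compactness}, along a subsequence, the pairs $(u_n(t_n),v_n(t_n))$ are tight in $L^2_{\mathrm{loc}}\times L^2_{\mathrm{loc}}$ with the strong topology, and their squared $L^2(-k,k)$-norms are uniformly integrable. Let $(w,w')$ be the limit in law of a further subsequence. By \eqref{eq:TransferClose}, almost surely $T_w(x,0;0)=T_{w'}(x,0;0)$ for all rational $x$, hence for all $x$. So $w=w'$ almost surely, and the integral in \eqref{eq:Goal} tends to zero in probability. Uniform integrability yields \eqref{eq:Goal}.
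\end{proof}

\section{Global well-posedness for almost periodic initial data}
\label{section:GWP}

Let $\Lambda\subseteq\R$ be a countable additive group, and let $\Omega$ be the compact metrizable group of its characters, with Haar probability measure. The flow $(\tau_x\theta)(\lambda)=e^{i\lambda x}\theta(\lambda)$ preserves the measure. By sending $e^{i\lambda x}$ to the function $\theta\mapsto\theta(\lambda)$, we identify the elements of $\B_2(\R)$ with frequencies in $\Lambda$ isometrically with $L^2(\Omega)$. For $f\in L^2(\Omega)$, the field
\begin{equation*}
f^\sharp(\theta,x)=f(\tau_x\theta)
\end{equation*}
is stationary, and $M(f^\sharp)=\|f\|^2_{L^2(\Omega)}$. If $\Lambda=\omega\cdot\Z^\nu$, then $\Omega=\T^\nu=(\R/2\pi\Z)^\nu$, $\tau_x\theta=\theta+x\omega$, and $\mathcal{H}^s_\Lambda=H^s(\T^\nu)$. In this case \eqref{eq:NLS} becomes
\begin{equation}
\label{eq:TorusNLS}
i\partial_tU+(\omega\cdot\nabla)^2U=2\sigma|U|^2U.
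\end{equation}

We use the classical theory of the periodic problem (see, e.g., \cite{Bourgain1993}). For both signs, smooth periodic data have unique global smooth periodic solutions. On compact time intervals the data-to-solution mapping is continuous in $H^k$, $k\geq1$, and bounded on bounded sets.

\begin{proof}[Proof~of~Theorem~\ref{thm:GWP}]
\emph{Periodic approximation.} Let $f\in L^2(\Omega)$ and $L\geq1$. For $(\theta,\gamma)\in\Omega\times[0,1]$ let $w_L(\theta,\gamma,\cdot)$ be the $L$-periodic function which equals $f^\sharp(\theta,\cdot)$ on $[-L\gamma,L-L\gamma)$. Then
\begin{equation*}
w_L(\theta,\gamma,x)=w_L(\tau_{-L\gamma}\theta,0,x+L\gamma).
\end{equation*}
Under the product measure $\tau_{-L\gamma}\theta$ and $\gamma$ are independent. So $w_L$ is a periodic field shifted by an independent variable, which is uniform over one period. Hence it is stationary.

For fixed $N$ and $k$, the bounded fields $\Theta_Nw_L$ and $\Theta_Nf^\sharp$ agree on $[-k,k]$ outside an event of probability $\mathcal{O}(k/L)$. Therefore $\Theta_nw_{L_n}\to f^\sharp$ in $\X$ if $L_n$ grows fast enough. The data $\Theta_nw_{L_n}$ are stationary and periodic, with deterministic bounds on all derivatives. They generate solutions $u_n$ which are regular on every $I$. By Theorem \ref{thm:Stability}, $u_n$ converges to some $u\in C(\R,\X)$, uniformly on compact time intervals.

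\smallskip

\emph{Definition of the flow.} On $\Omega\times[0,1]^2$, the solutions $u_n(\theta,\gamma)$ and $u_n(\theta,\gamma')$ have data with the same limit. By Theorem \ref{thm:Stability}, $u$ does not depend on $\gamma$. Comparing $u_n(\tau_y\theta,\gamma,t,x)$ with $u_n(\theta,\gamma,t,x+y)$ in the same way, we find for all $t$ and $y$
\begin{equation*}
u(\tau_y\theta,t,x)=u(\theta,t,x+y)\quad\text{for almost every }(\theta,x).
\end{equation*}
Thus $u(\tau_{-x}\theta,t,x)$ agrees almost everywhere with a function of $\theta$ alone, which we call $S(t)f$. Then $u(t)=(S(t)f)^\sharp$ and $S(\cdot)f\in C(\R,L^2(\Omega))$. Conservation of $M(u_n(t))$ gives conservation of the norm. By Theorem \ref{thm:Stability}, any regular solutions $v_n$ over $\Omega\times[0,1]$ satisfy
\begin{equation}
\label{eq:Characterization}
v_n(0)\to f^\sharp\text{ in }\X\quad\Longrightarrow\quad v_n\to(S(\cdot)f)^\sharp\text{ in }C(I,\X).
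\end{equation}
Applying this to $u_n(t'+\cdot)$ and $S(t')f$ gives the group property.

If $\Lambda\subseteq\Lambda'$, then restriction of characters preserves Haar measure and intertwines the flows, and the above construction commutes with the pull-back. So $S(t)f$ does not depend on the choice of $\Lambda$, and $S(t)$ is defined on all of $\B_2(\R)$. Choosing $\Lambda$ minimal gives the statement on the frequencies.

\smallskip

\emph{Proof of} (i). Let $f_j\to f$ in $\B_2(\R)$. All frequencies lie in one countable group $\Lambda$. Choose a periodic approximation $v_j$ within distance $1/j$ of $(S(\cdot)f_j)^\sharp$ in the metric of $C(I,\X)$. Then $v_j(0)\to f^\sharp$, and \eqref{eq:Characterization} shows $S(\cdot)f_j\to S(\cdot)f$ in $C(I,L^2(\Omega))$.

\smallskip

\emph{Proof of} (ii). If $U$ is a smooth solution to \eqref{eq:TorusNLS} on $I$, then $U^\sharp$ is regular, so $U(t)=S(t)U(0)$ by \eqref{eq:Characterization}. By \cite[Section~5.3]{Schippa}, for $s>\frac b2$ the local solutions exist for a time depending on the $\mathcal{H}^s_\Lambda$-norm, depend continuously on the data, and keep any higher regularity of the data. We approximate $f$ in $\mathcal{H}^s_\Lambda$ by trigonometric polynomials and use (i). This gives (ii) on the first time interval, and the group property allows us to iterate.

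\smallskip

\emph{Uniqueness.} By (i) and density, it suffices to see that (ii) determines $S(t)f$ for all $t$ if $f$ is a trigonometric polynomial. Its frequencies lie in some $\Lambda=\omega\cdot\Z^\nu$. For large $s$ we have $\mathcal{H}^s_\Lambda\subseteq M^5_{\infty,1}(\R)\subseteq L^\infty(\R)$. By \cite{KWXZ}, which we use only here, \eqref{eq:NLS} is globally well-posed in $M^5_{\infty,1}(\R)$ for both signs. So the local solution stays bounded on bounded time intervals. As the orbits of $\tau$ are dense in $\T^\nu$, the same is true for $U$. The estimate $\||U|^2U\|_{H^s}\lesssim\|U\|_{L^\infty}^2\|U\|_{H^s}$ and Gr\"onwall's inequality show that $U$ is global.
\end{proof}

\begin{remark}
The construction of $S(t)$ on $L^2(\Omega)$ applies without change to any jointly measurable, measure preserving flow on a probability space. In particular, it gives global dynamics for every stationary random initial datum with finite second moment.
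\end{remark}

\section{Examples}
\label{section:Examples}

We prove Theorem \ref{thm:Inflation} in the formulation \eqref{eq:TorusNLS}. The data concentrate near a piece of an orbit of $\tau$, transversally to which there is no dispersion.

\subsection{Small dispersion}

Let $\mathcal{A}$ be the algebra of absolutely convergent Fourier series on $\T^\nu$, and let $\partial_\omega=\omega\cdot\nabla$. For $A>0$ the function $U(t)=AV(A^2t)$ solves \eqref{eq:TorusNLS} if
\begin{equation*}
i\partial_tV+A^{-2}\partial_\omega^2V=2\sigma|V|^2V.
\end{equation*}
Let $V(0)=V_0$ be smooth and real with $\sum_{j\leq2}\|\partial_\omega^jV_0\|_{\mathcal{A}}\lesssim1$, and fix $t_*>0$. The function $W(t)=V_0e^{-2i\sigma tV_0^2}$ solves the equation without the dispersive term. Both $W$ and $\partial_\omega^2W$ are $\mathcal{O}_{t_*}(1)$ in $\mathcal{A}$ on $[0,t_*]$. The linear propagator is an isometry of $\mathcal{A}$. So, as long as $\|V-W\|_{\mathcal{A}}\leq1$, Duhamel's formula gives
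\begin{equation*}
\|(V-W)(t)\|_{\mathcal{A}}\lesssim_{t_*}A^{-2}+\int_0^t\|(V-W)(t')\|_{\mathcal{A}}dt'.
\end{equation*}
Smoothness persists while $V$ is bounded. By Gr\"onwall's inequality and continuity, for large $A$ the smooth solution exists on $[0,t_*]$, and
\begin{equation}
\label{eq:SmallDispersion}
\|V(t_*)-W(t_*)\|_{L^\infty}\lesssim_{t_*}A^{-2}.
\end{equation}

\subsection{Norm inflation}

Choose $c>0$ such that $\theta=x\omega+(y,0)$ defines coordinates on $\T^\nu$ for $(x,y)\in\R\times\R^b$ with $|x|,|y|<4c$. In these coordinates $\partial_\omega=\partial_x$. Let $\chi\in C_c^\infty(\R)$ be even with $0\leq\chi\leq1$, $\chi=1$ on $[-c,c]$, and $\chi=0$ outside $[-\frac32c,\frac32c]$. For $k\geq0$ let
\begin{equation*}
\phi_k(x,y)=\chi(x)\chi(2^k|y|).
\end{equation*}
The Fourier coefficient of $\phi_k$ at $n=(n',n_\nu)$ is $\mathcal{O}_N\big(2^{-kb}(1+|n\cdot\omega|+2^{-k}|n'|)^{-N}\big)$ for every $N$. Summing first in $n_\nu$, we obtain
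\begin{equation}
\label{eq:Bumps}
\sum_{j\leq2}\|\partial_\omega^j\phi_k\|_{\mathcal{A}}\lesssim1,\qquad\|\phi_k\|_{H^a}\lesssim_a2^{k(a-b/2)}\quad\text{for }a\geq0.
\end{equation}
For the lower bounds we use the function $Z(x,y)=\chi(x/2)\chi(|y|/2)V(t_*,\theta)$ on $\R^\nu$, which satisfies $\|Z\|_{L^2_x\dot H^s_y}\lesssim\|V(t_*)\|_{H^s}$.

\begin{proof}[Proof~of~Theorem~\ref{thm:Inflation}]
Fix $\delta>0$ and $t_*>0$. We choose $V_0$ and $A$ depending on $K\in\N$, such that $\|U(0)\|_{H^s}\lesssim\delta$ and $A\to\infty$ as $K\to\infty$. We shall show that, along a sequence of $K$,
\begin{equation}
\label{eq:InflationGoal}
\liminf_{K\to\infty}\|U(A^{-2}t_*)\|_{H^s}\gtrsim\delta\,C(t_*),\qquad\lim_{t_*\to\infty}C(t_*)=\infty.
\end{equation}
The theorem follows by taking first $\delta$ small, then $t_*$ large, and then $K$ large.

\smallskip

\emph{The case $0<s<\frac b2$.} Let $V_0=\phi_K$ and $A=\delta2^{K(b/2-s)}$. By \eqref{eq:SmallDispersion}, $Z(x,2^{-K}y)$ converges uniformly on $\R^\nu$ to $W_*=\phi_0e^{-2i\sigma t_*\phi_0^2}$. By scaling,
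\begin{equation*}
A\|Z\|_{L^2_x\dot H^s_y}=\delta\|Z(x,2^{-K}y)\|_{L^2_x\dot H^s_y}.
\end{equation*}
Weak lower semicontinuity gives the lower bound in \eqref{eq:InflationGoal} with $C(t_*)=\|W_*\|_{L^2_x\dot H^s_y}$. For $|x|\leq c$, the function $W_*(x,\cdot)$ does not depend on $x$ and has modulus $\chi(|y|)$. As $t_*\to\infty$, it tends weakly to zero on the open set where $\chi'(|y|)\neq0$. So it has no subsequence converging in $L^2_y$, and Rellich's theorem shows $C(t_*)\to\infty$.

\smallskip

\emph{The case $s=\frac b2$.} Let $V_0=K^{-1}\sum_{k=1}^K\phi_k$ and $A=\delta K^{1/2}$. For $j\leq k$, \eqref{eq:Bumps} gives
\begin{equation*}
|(\phi_j,\phi_k)_{H^{b/2}}|\leq\|\phi_j\|_{H^b}\|\phi_k\|_{L^2}\lesssim2^{(j-k)b/2}.
\end{equation*}
Hence $\|AV_0\|_{H^{b/2}}\lesssim\delta$. Take $\varphi\in C_c^\infty(\{\frac34c<|y|<c\})$ with $\int\varphi=1$, and let
\begin{equation*}
Z_k(x)=\int Z(x,2^{-k}y)\varphi(y)dy.
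\end{equation*}
The function $\vartheta(\xi)=|\hat\varphi(-\xi/2)-\hat\varphi(-\xi)|$ on $\R^b$ is $\mathcal{O}(|\xi|)$ and decays rapidly. So $\int|\xi|^{-b}\vartheta(\xi)d\xi<\infty$ and $\sum_k\vartheta(2^{-k}\xi)\lesssim1$. Taking the Fourier transform in $y$ and using the Cauchy--Schwarz inequality, we find
\begin{equation}
\label{eq:Increments}
\sum_k|Z_{k+1}(x)-Z_k(x)|^2\lesssim\sum_k\int|\hat Z(x,\xi)|^2|\xi|^b\vartheta(2^{-k}\xi)d\xi\lesssim\|Z(x,\cdot)\|^2_{\dot H^{b/2}}.
\end{equation}
For $|x|\leq c$, $y\in\operatorname{supp}\varphi$, and $0\leq k\leq K$ we have $V_0(x,2^{-k}y)=k/K$. Thus \eqref{eq:SmallDispersion} gives
\begin{equation*}
Z_k(x)=P(k/K)+\mathcal{O}_{t_*}(A^{-2}),\qquad P(a)=ae^{-2i\sigma t_*a^2}.
\end{equation*}
Since $\int_0^1|P'|\geq\frac43t_*$, there is $N=N(t_*)$ with $\sum_{j=0}^{N-1}|P(\frac{j+1}N)-P(\frac jN)|\geq t_*$. Let $K$ run through the multiples of $N$. By \eqref{eq:Increments} and the Cauchy--Schwarz and triangle inequalities, uniformly for $|x|\leq c$,
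\begin{equation*}
K^{\frac12}\|Z(x,\cdot)\|_{\dot H^{b/2}}\gtrsim\sum_{k=0}^{K-1}|Z_{k+1}-Z_k|\geq\sum_{j=0}^{N-1}|Z_{(j+1)K/N}-Z_{jK/N}|\geq t_*-o(1).
\end{equation*}
This is \eqref{eq:InflationGoal} with $C(t_*)=t_*$.
\end{proof}

\end{document}
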